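\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\title{Short Words in the Lower Central Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{lower central series} of a free group $F$ is given by $\gamma_1=F$ and $\gamma_{k+1}=[\gamma_k,F]$. We study how short a nontrivial element of $\gamma_k$ can be. Elements of length $O(k^{1.441})$ are known, but the known lower bounds, which go back to Fox in 1953, are only linear in $k$.

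We prove three lower bounds. First, every nontrivial element of $\gamma_k$ has length $\Omega\big(k(\log k)^{1/20}\big)$, so the growth is not linear. In particular, a reduced lattice path with $n$ steps is determined by $o(n)$ levels of its signature. Next, every Brunnian word on $h$ generators, that is, every solution of the picture-hanging puzzle with $h$ nails, has length at least $(h/2)^{10/9}$. Finally, in rank two, an element of $\gamma_k$ outside the second derived subgroup has length at least $k^{3/2-o(1)}$. Our method involves rotation-invariant product statistics resembling those that Narayanan and Ren used for circular trace reconstruction.
\end{abstract}

\section{Introduction}

Let $F$ be a free group on a finite alphabet $\Sigma$ with at least two letters. The subgroups $\gamma_1=F$ and $\gamma_{k+1}=[\gamma_k,F]$ have trivial intersection, so the quantity
\[\alpha(k):=\min\{|w| : w\in\gamma_k,\ w\neq 1\}\]
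tends to infinity, where $|w|$ denotes reduced length. In other words, $\alpha(k)$ is the length of the shortest law that holds in all nilpotent groups of class less than $k$. The main question is how fast it grows. Fox \cite{Fox53} proved that $\alpha(k)\ge k/2$, and Malestein and Putman \cite{MP10} proved that $\alpha(k)\ge k$. Balanced iterated commutators give $\alpha(k)=O(k^2)$. Elkasapy and Thom \cite{ET15} found much shorter words, and Elkasapy \cite{Elk16} lowered the exponent to $\log 2/\log\varphi=1.4404\ldots$, where $\varphi$ is the golden ratio.

Several relatives of this question have also been studied. These include short words in the derived series \cite{ET15}, self-intersections of curves that lie deep in the lower central series \cite{MP10}, and short Brunnian words \cite{GG07,DDM14}.

To our knowledge, it has remained open whether $\alpha(k)$ grows faster than linearly. In this paper, we prove that it does. We regard an element of $\gamma_k$ as a circular word whose low-order statistics all vanish. We then construct a statistic of that word which does not vanish, and we bound its order.

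\subsection{Main Results and Comparison to Earlier Bounds}

Our first result, proven in Section \ref{Main}, is the superlinear lower bound.

\begin{theorem}\label{MainThm}
There is an absolute constant $c>0$ such that $\alpha(k)\ge c\,k(\log k)^{1/20}$ for all $k\ge 1$.
\end{theorem}

We have not optimized the exponent $1/20$. The theorem rules out linear growth, but it does not determine the order of $\alpha(k)$, and a polynomial gap to the upper bound remains.

Theorem \ref{MainThm} is also a statement about reconstruction. A reduced word is a lattice path without backtracking. The first $j$ levels of its signature determine, and are determined by, its class modulo $\gamma_{j+1}$. Hambly and Lyons \cite{HL10} showed that a number of levels linear in the length determines the path. Applying Theorem \ref{MainThm} to the quotient of two words gives a sublinear bound.

\begin{corollary}
Two reduced lattice paths from the origin with at most $n$ steps are equal if their signatures agree up to level $Cn/(\log n)^{1/20}$, where $n\ge2$ and $C$ is an absolute constant.
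\end{corollary}

The next result concerns deleting generators. A nontrivial word on $h$ generators is \emph{Brunnian} if it becomes trivial when all occurrences of any one generator are deleted. Such a word describes a way to hang a picture on $h$ nails so that it falls when any nail is removed. There are Brunnian words of length $O(h^2)$ \cite{GG07,DDM14}. The best lower bound we know of has order $h\,2^{\sqrt{\log_2 h}}=h^{1+o(1)}$, and is due to Fulek and Avvakumov (see \cite{Was21}). In Section \ref{Brunnian}, we improve this by a power of $h$.

\begin{theorem}\label{BrunnianThm}
Every nontrivial word of length $n$ remains nontrivial after deleting all but some set of at most $2n^{9/10}-1$ generators. In particular, a Brunnian word on $h$ generators has length at least $(h/2)^{10/9}$.
\end{theorem}

Our last result covers the words for which the simplest statistic already suffices. It is the model for our approach, although the other proofs do not depend on it, so we prove it in Appendix \ref{Omitted}.

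\begin{proposition}\label{Metabelian}
If $F$ has rank two and $w\in\gamma_k$ lies outside $F''=[\gamma_2,\gamma_2]$, then $|w|\ge k^{3/2-o(1)}$.
\end{proposition}

Since $3/2>1.441$, the shortest elements of $\gamma_k$ in rank two lie in $F''$ for all large $k$. This is why we need statistics of higher order.

\subsection{Motivation and Relation to Other Work}

Short elements of $\gamma_k$ give almost laws for compact groups \cite{ET15}, and they drive Kuperberg's improvement of the Solovay--Kitaev algorithm \cite{Kup23}. A lower bound on $\alpha(k)$ limits what these constructions can achieve.

The problem is also the signed version of the $k$-deck problem. For a word without inverses, the class modulo $\gamma_{k+1}$ records how often each string of length at most $k$ occurs as a subsequence. In that setting, $k=O(\sqrt n)$ determines a word of length $n$ \cite{KR97} (see also \cite{Sco97}). The proofs use one generating polynomial, which is nonzero because the two words differ at some position. For words with inverses, the corresponding polynomial can cancel completely.

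A similar cancellation occurs in circular trace reconstruction. There, averaging over rotations destroys the information in the generating polynomial $P(z)$ of a string. Narayanan and Ren \cite{NR21} overcame this in two steps. They replaced $P(z)$ by a product $P(z)^tP(z^{-t})$, which is invariant under rotation at roots of unity, and showed that such a product still separates strings when the length has at most two prime factors. They then used a Littlewood-type inequality \cite{BE97} to show that a nonzero polynomial of this kind cannot be too flat near $z=1$. Our argument has a similar shape, though both steps need different proofs here.

Two ingredients come from earlier work. The short cycle in Lemma \ref{ShortWords} is found by the kind of argument that Elkasapy and Thom \cite{ET15} used for the derived series. Lemma \ref{Curve} is a weak form of known results on Hilbert functions of points \cite{BGM94}, and we include a direct proof.

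\subsection{Proof Overview}

Let $w$ be a shortest nontrivial element of $\gamma_k$, and let $n=|w|$. The path of $w$ is a simple closed curve in the Cayley graph of $F/\gamma_k$. The vertices of this graph have integer coordinates, namely the Magnus coefficients, and each coordinate has a weight. We forget the coordinates one at a time, starting with the heaviest. When we forget a coordinate $X$, the edges of the path may all cancel. In that case, we first multiply by the least power $X^j$ that prevents this. Because the lower powers cancel, the result is again a cycle, and it does not depend on where the circular word starts. At the end we have a nonzero statistic, which shows that $k\le 1+\sum j\omega$, where $\omega$ is the weight of $X$.

Using the power $X^j$ shrinks the support of the cycle by a factor of at least $j+1$. The new support contains a loop, which spells an element of $\gamma_\omega$. With a small saving at the first step, this gives
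\[\sum j\,\alpha(\omega)\le \tfrac56\, n.\]
So if all the weights that occur are large, then $\alpha(k)/k$ exceeds the earlier ratios $\alpha(\omega)/\omega$ by a constant factor.

The difficulty is a small weight that occurs with a huge exponent. This corresponds to a polynomial that vanishes at $1$ to an order proportional to its number of terms. A Littlewood-type bound cannot exclude this, because our coefficients may be as large as those of $(z-1)^j$. Instead, we show that such a flat cycle lies on an algebraic curve of low degree. The generators move the components of this curve to one another, which forces the cycle to follow a few periodic lines. A function on a line with few jumps cannot be flat.

For Brunnian words, we count the generators that a statistic involves instead of its weight. High powers then cost nothing, so the difficulty disappears and we gain a power of $h$.

\subsection{Outline}

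Section \ref{Prelim} collects notation and standard facts. Section \ref{Statistics} constructs the nonzero statistic. We prove Theorem \ref{MainThm} in Section \ref{Main} and Theorem \ref{BrunnianThm} in Section \ref{Brunnian}, and list open problems in Section \ref{Conclusion}. Appendix \ref{Omitted} contains the proofs of Lemma \ref{Curve} and Proposition \ref{Metabelian}.

\section{Preliminaries}\label{Prelim}

The \emph{Magnus expansion} sends each $a\in\Sigma$ to $1+x_a$, in the ring of power series in noncommuting variables $x_a$. We identify monomials with strings $u$ over $\Sigma$, and write $c_u(g)$ for the coefficient of $u$ in the expansion of $g\in F$. The empty string has $c_\emptyset=1$. The \emph{weight} of $c_u$ is the length $|u|$, and the weight of a polynomial in the $c_u$ is its weighted degree.

\begin{lemma}[\cite{MKS66,CFL58}]\label{Magnus}
The following hold.
\begin{enumerate}[label=(\alph*),nosep]
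\item We have $g\in\gamma_k$ if and only if $c_u(g)=0$ whenever $1\le|u|<k$.
\item As a function on $F$, the product $c_uc_v$ is a linear combination of functions $c_{u'}$, where $|u'|\le|u|+|v|$ and $u'$ uses only letters of $u$ and $v$.
\item If $g\ne1$, then $c_u(g)\ne0$ for some $u$ with $1\le|u|\le|g|$. In particular, $\alpha(k)\ge k$.
\item If $u=u'a$, then $c_u(ga)=c_u(g)+c_{u'}(g)$. If $u$ does not end in $a$, then $c_u(ga)=c_u(g)$.
\end{enumerate}
\end{lemma}

For (c), write $g=a_1^{p_1}\cdots a_r^{p_r}$ with consecutive letters distinct and all $p_i\ne0$, and take $u=a_1\cdots a_r$. Then $c_u(g)=p_1\cdots p_r$.

Next, let $N$ be a normal subgroup of $F$. The Cayley graph of $F/N$ has an edge $(g,a)$ from $g$ to $ga$ for each $g\in F/N$ and $a\in\Sigma$.

\begin{definition}
A \emph{chain} on $F/N$ is a finitely supported rational function $y$ on the edges. For a function $f$ on $F/N$, we write $\langle y,f\rangle_a:=\sum_g y(g,a)f(g)$. The chain is a \emph{cycle} if
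\[\sum_{g,a}y(g,a)\big(f(ga)-f(g)\big)=0\quad\text{for every } f,\]
that is, if flow is conserved at every vertex. The \emph{image} of $y$ on a further quotient is obtained by summing over fibers.
\end{definition}

The support of a nonzero cycle contains a \emph{circuit}, meaning a simple closed path, possibly a loop. A circuit spells a nontrivial reduced word in $N$.

A word $w$ traces a path starting at $1$. Let $[w]$ be the chain on $F$ that counts its edges, with sign $-1$ for those traversed backwards. Summing Lemma \ref{Magnus}(d) along the path gives
\begin{equation}\label{Fox}
\langle [w],c_u\rangle_a=c_{ua}(w).
\end{equation}

\begin{definition}
A chain $y$ on $F/\gamma_{W+1}$ is \emph{$d$-flat} if $\langle y,f\rangle_a=0$ for every $a\in\Sigma$ and every polynomial $f$ of weight at most $d$ in the coordinates $c_u$, $|u|\le W$.
\end{definition}

Finally, we need some facts about curves. A \emph{curve} is a finite union of irreducible algebraic curves in a complex affine space, and its degree is the sum of their degrees. Generic projection to the plane and B\'ezout's theorem give the following for a curve of degree at most $\delta$. It has at most $\delta$ components, and at most $\delta^2$ points lie on two components. Each component meets a hyperplane not containing it in at most $\delta$ points. For any point off the curve, some polynomial of degree at most $\delta$ vanishes on the curve but not at that point.

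\begin{lemma}\label{Curve}
Let $\nu$ be a function on $\BQ^M$ whose support $S$ has $m\ge1$ points, and let $d\ge6\sqrt m$ be an integer. Suppose that $\sum_{z}\nu(z)f(z)=0$ for every polynomial $f$ of degree at most $d$. Then $S$ lies on a curve of degree at most $32m^2/d^2$.
\end{lemma}

\section{Invariant Statistics: Construction}\label{Statistics}

Call a list $u_1,\dots,u_M$ of distinct nonempty strings \emph{admissible} if every nonempty proper consecutive substring of $u_l$ appears before $u_l$. Fix such a list, and put
\[X_l:=c_{u_l},\qquad N_l:=\{g\in F: X_1(g)=\dots=X_l(g)=0\},\]
so that $N_0=F$. The monomials other than $\emptyset,u_1,\dots,u_l$ span a two-sided ideal. Hence $N_l$ is a normal subgroup, and two elements agree modulo $N_l$ exactly when they have the same values of $X_1,\dots,X_l$.

Let $w$ be a shortest nontrivial element of $N_M$, and let $n=|w|$. By minimality, $w$ is cyclically reduced and its path in $F/N_M$ is a circuit. So the image $y_M$ of $[w]$ on $F/N_M$ is a nonzero cycle.

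Suppose we have defined a nonzero chain $y_l$ on $F/N_l$, where $l\ge1$. Let $j_l$ be the least $j\ge0$ for which the chain $(g,a)\mapsto X_l(g)^jy_l(g,a)$ has a nonzero image on $F/N_{l-1}$, and let $y_{l-1}$ be that image. Such a $j$ exists by the Vandermonde determinant, since the edges in one fiber have distinct values of $X_l$.

Write $Q_l:=\prod_{i>l}X_i^{j_i}$. By construction, every function $f$ on $F/N_l$ satisfies
\begin{equation}\label{Pairing}
\langle y_l,f\rangle_a=\langle[w],Q_lf\rangle_a.
\end{equation}
Since $y_0\neq0$, the statistic $\langle[w],Q_0\rangle_a$ is nonzero for some letter $a$. It plays the role of the product in \cite{NR21}. Indeed, rotating $w$ translates its path, which changes $X_l$ by a function on $F/N_{l-1}$. The minimality of $j_l$ cancels this change, so the statistic is the same for every rotation. The same cancellation proves the property that we will actually use.

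\begin{lemma}\label{IsCycle}
Every $y_l$ is a cycle.
\end{lemma}

\begin{proof}
Suppose that $y_l$ is a cycle, and write $X=X_l$ and $j=j_l$. For a function $f$ on $F/N_{l-1}$, apply the cycle condition to $fX^j$ to get
\[0=\sum_{g,a}y_l(g,a)X(g)^j\big(f(ga)-f(g)\big)+\sum_{g,a}y_l(g,a)f(ga)\big(X(ga)^j-X(g)^j\big).\]
By Lemma \ref{Magnus}(d), the increment $X(ga)-X(g)$ depends only on $a$ and on $g$ modulo $N_{l-1}$. So on each fiber, the second sum is a combination of the moments $\sum y_lX^i$ with $i<j$. These all vanish. Hence the first sum is zero, which is the cycle condition for $y_{l-1}$.
\end{proof}

Let $l_1>\dots>l_r$ be the indices $l$ with $j_l\ge1$. We call them the \emph{steps}, and put
\[e_i:=j_{l_i},\qquad m_1:=2e_1,\qquad m_i:=(e_i+1)m_{i-1}\quad(i\ge2).\]
Note that $m_i\ge2^i$.

\begin{lemma}\label{ShortWords}
For each $i$, the subgroup $N_{l_i-1}$ contains a nontrivial word of length at most $n/m_i$. If $r\ge1$, then $N_{l_1-1}$ also contains one of length at most $n/3$.
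\end{lemma}

\begin{proof}
We claim that each edge in the support of $y_{l_i-1}$ is the image of at least $m_i$ edges of the path of $w$.

For $i=1$, the chain $y_{l_1}$ is simply the image of $[w]$. Consider the fiber over an edge in the support of $y_{l_1-1}$. List the values of $X_{l_1}$ at the edges where $y_{l_1}$ is positive, with multiplicity $y_{l_1}$, and do the same for $-y_{l_1}$. These two multisets are different, but they have the same power sums of degrees $0,\dots,e_1-1$. By Newton's identities, each has at least $e_1$ elements. So at least $2e_1$ edges of the path lie in this fiber.

At any later index $l$, a fiber whose first nonzero moment has degree $j_l$ contains at least $j_l+1$ edges of the support of $y_l$. The claim follows by induction. Thus $y_{l_i-1}$ is a nonzero cycle with at most $n/m_i$ edges, and a circuit in its support gives the required word.

For the last statement, let $\Gamma$ be the subgraph traced by $w$ in $F/N_{l_1-1}$. The image of $[w]$ there is zero, so each edge is traversed at least twice, and $\Gamma$ has at most $n/2$ edges. The path is closed and never backtracks, so $\Gamma$ has no leaves. If $\Gamma$ were a single circuit, the path would wind around it in one direction and have nonzero image. So the cycle space of $\Gamma$ over $\mathbb F_2$ contains a two-dimensional subspace. Its three nonzero elements cover each edge at most twice in total, so one of them has at most $n/3$ edges. That element contains a circuit.
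\end{proof}

\section{Lower Central Series: Lower Bound}\label{Main}

In this section, we prove Theorem \ref{MainThm}. We begin with the proposition that takes the place of the Littlewood-type bound.

\begin{proposition}\label{Flat}
Let $0<\eps<1$, and let $V,W,n$ be positive integers with $W\ge16V/\eps$ and $n\ge(W/\eps)^{16}$. If $y$ is an $\eps n$-flat cycle on $F/\gamma_{W+1}$ supported on at most $n$ edges, then the image of $y$ on $F/\gamma_{V+1}$ is zero.
\end{proposition}

\begin{proof}
Let $U$ be the group of complex power series in the $x_a$ with constant term $1$, modulo terms of degree greater than $W$. It is an affine space with coordinates $c_u$, $1\le|u|\le W$, and right multiplications are affine automorphisms of it. The group $F/\gamma_{W+1}$ consists of rational points of $U$, and we extend $y$ by zero to $U\times\Sigma$. A polynomial of degree $d$ on $U$ has weight at most $dW$.

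Put $B=W/\eps\ge16$ and $\delta=256B^2$. Since $W^3\le\eps B^3$ and $n\ge B^{16}$, we have
\begin{equation}\label{Room}
3\delta^3W^3\le\eps n.
\end{equation}
Let $S_a$ be the support of $y(\cdot,a)$. We apply Lemma \ref{Curve} with $d=\lfloor n/B\rfloor\ge n/(2B)\ge6\sqrt n$. Since $\sum_a|S_a|\le n$, there are curves $Z_a\supseteq S_a$ whose degrees sum to at most $32n^2/d^2\le\delta/2$. So $Z=\bigcup_a(Z_a\cup Z_aa)$ has degree at most $\delta$. Let $E$ be the set of points lying on two components of $Z$, so that $|E|\le\delta^2$.

Call a component \emph{horizontal} if some coordinate of weight at most $V$ is nonconstant on it. Right multiplication preserves this property, because truncation to degree $V$ is a homomorphism. Call a point of $S_a$ \emph{private} to a component $C$ of $Z_a$ if it lies on no other component of $Z_a$.

We define a labelled graph $\CG$ as follows. It has an edge $(C,a)$ from $C$ to $Ca$ whenever $C$ is a horizontal component of $Z_a$ with a private point of $S_a$. Its vertices are the ends of these edges. Our goal is to show that $\CG$ is empty.

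\medskip\noindent\emph{Claim 1: Each edge of $\CG$ has at least $\eps n/(2V)$ private points. Hence $\CG$ has at most $2V/\eps$ edges.}

Let $(C,a)$ be an edge with $m$ private points, and fix one of them, $g$. Choose a polynomial $\Phi$ of degree at most $\delta$ that vanishes on the other components of $Z_a$ but not at $g$. Choose a coordinate $X$ of weight at most $V$ that is nonconstant on $C$.

For each other private point $g'$, we multiply $\Phi$ by an affine function vanishing at $g'$ but not at $g$. If $X(g')\ne X(g)$, we use $X-X(g')$, which has weight at most $V$. At most $\delta$ points remain, and their factors have weight at most $W$. The product has weight at most $2\delta W+mV$, and it is nonzero at exactly one point of $S_a$. Flatness forces $2\delta W+mV>\eps n$, and \eqref{Room} gives the claim.

\medskip\noindent\emph{Claim 2: Let $g\notin E$ lie on a horizontal component $C$ of $Z$. If an edge of the support of $y$ leaves (respectively, enters) $g$ with label $a$, then an edge of $\CG$ leaves (respectively, enters) $C$ with label $a$.}

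If $g\in S_a$, then $C$ is a component of $Z_a$ and $g$ is private to it. If $ga^{-1}\in S_a$, then $C$ is the only component of $Z_aa$ through $g$, so $ga^{-1}$ is private to $Ca^{-1}$. This proves the claim.

\medskip\noindent\emph{Claim 3: Each connected component of $\CG$ is a circuit.}

Consider either end of an edge of $\CG$. By Claim 1 and \eqref{Room}, the edge has more than $|E|$ private points. So one of the corresponding edges of the support has this end outside $E$. Since $y$ is a cycle, a second edge of the support meets that point, with a different label or direction. By Claim 2, every vertex of $\CG$ therefore has degree at least $2$.

We next observe the following. Suppose that $Cv=C$, where $C$ is an irreducible curve and $v$ is a nontrivial word of length at most $W$. Then, for any $g\in C$,
\begin{equation}\label{Line}
C=\{gv^t:t\in\BC\},
\end{equation}
where $v^t$ is defined by the binomial series. To see this, take a shortest nonempty $u$ with $c_u(v)\ne0$. It has $|u|\le W$ by Lemma \ref{Magnus}(c), and
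\begin{equation}\label{Parameter}
c_u(gv^t)=c_u(g)+t\,c_u(v).
\end{equation}
So the right side of \eqref{Line} is a closed irreducible curve. It meets $C$ for every integer $t$, and hence equals $C$.

Now suppose that a component of $\CG$ is not a circuit. Then a spanning tree omits at least two of its edges. These give two closed paths at a common vertex $C$, each of length at most $4V/\eps$, which spell words $v_1$ and $v_2$. At each vertex of $\CG$, at most one edge with a given label enters and at most one leaves. So $v_1$ and $v_2$ generate a free group of rank two. Their commutator is nontrivial and has length at most $16V/\eps\le W$, so it is nontrivial in $U$ by Lemma \ref{Magnus}(c). However, $Cv_1=Cv_2=C$, so \eqref{Line} shows that $v_2=v_1^t$ in $U$ for some $t$. Then $v_1$ and $v_2$ commute in $U$, a contradiction.

\medskip\noindent\emph{Claim 4: The graph $\CG$ is empty.}

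Suppose that $(C,a)$ is an edge, and take $g$ and $\Phi$ as in Claim 1. Reading the circuit that begins with this edge gives a nontrivial word $v$ with $|v|\le W$ and $Cv=C$. So \eqref{Line} holds. Since $C$ is horizontal, the string $u$ in \eqref{Parameter} has $|u|\le V$. Thus, on $C$, the parameter $t$ is a polynomial of weight at most $V$.

Put $\theta(t):=y(gv^t,a)$, and follow the word $v$ from $gv^t$. At each vertex that we reach outside $E$, Claims 2 and 3 show that the support of $y$ can contain only the edge by which we arrived and the edge by which we continue. So if all $|v|$ vertices reached lie outside $E$, conservation of flow gives $\theta(t+1)=\theta(t)$. A point of $E$ and a position in $v$ determine at most one $t$. Hence $\theta(t+1)\ne\theta(t)$ for at most $\delta^2W$ values of $t\in\BC$.

The function $\Phi(gv^t)$ is a polynomial in $t$ of degree at most $D:=\delta W$. The product $\rho(t):=\Phi(gv^t)\theta(t)$ is finitely supported, and $\rho(0)\neq 0$. Let $\Delta$ denote the difference operator, $\Delta\rho(t)=\rho(t+1)-\rho(t)$. Then $\Delta^{D+1}\rho$ is nonzero, and it is supported on at most $(D+1)\delta^2W$ points.

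By interpolation, some polynomial $q$ of degree less than $(D+1)\delta^2W$ has $\sum_tq(t)\Delta^{D+1}\rho(t)\ne0$. Summing by parts, we get a polynomial $q_1$ of no larger degree with $\sum_tq_1(t)\rho(t)\ne0$. Since $\Phi$ vanishes on the other components of $Z_a$, this sum equals $\langle y,\Phi\, q_1(t)\rangle_a$. The weight of $\Phi\, q_1(t)$ is at most
\[D+V(D+1)\delta^2W\le3\delta^3W^3\le\eps n,\]
which contradicts flatness.

\medskip
By Claim 4, each point of $S_a$ lies in $E$ or on a component that is not horizontal. So $S_a$ has at most $\delta^2+\delta$ images in $F/\gamma_{V+1}$. Each of these images can be separated from all the others by a polynomial of weight at most $(\delta^2+\delta)V\le\eps n$ in the coordinates of weight at most $V$. By flatness, the image of $y$ is zero.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{MainThm}]
For real $x\ge1$, let $\psi(x):=\inf_{k\ge x}\alpha(k)/k$. This function is nondecreasing and at least $1$. We show that for all $k$ larger than an absolute constant,
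\begin{equation}\label{Recursion}
\frac{\alpha(k)}{k}\ge\min\Big\{\log k,\ \frac76\,\psi(k^{1/20})\Big\}.
\end{equation}
Let $n=\alpha(k)$, and assume that $n\le k\log k$. Put $\eps=1/(100\log k)$, so that $\eps n\le k/100$.

We apply Section \ref{Statistics} to the list of all nonempty strings of length less than $k$, ordered by length. Then $N_M=\gamma_k$. Let $\omega_i:=|u_{l_i}|$ be the weight of the $i$th step, so that $\omega_1\ge\omega_2\ge\cdots$ and $N_{l_i-1}\subseteq\gamma_{\omega_i}$. By \eqref{Fox}, \eqref{Pairing} and Lemma \ref{Magnus}(a,b), if $\langle y_l,f\rangle_a\ne0$ for a polynomial $f$ of weight at most $d$, then
\begin{equation}\label{Detect}
k\le1+d+\sum_{i:\,l_i>l}e_i\omega_i.
\end{equation}
Taking $l=0$ and $f=1$ gives $k\le1+\sum_ie_i\omega_i$. In particular, there is at least one step.

Lemma \ref{ShortWords} gives $\alpha(\omega_i)\le n/m_i$. For $i\ge2$, we have $e_i/m_i=1/m_{i-1}-1/m_i$. Therefore, for $1\le t\le r$,
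\begin{equation}\label{Tail}
\sum_{i>t}e_i\,\alpha(\omega_i)\le\frac n{m_t}\le\frac n{2^t}.
\end{equation}
If $e_1=1$, then $\alpha(\omega_1)\le n/3$ and $m_1=2$. If $e_1\ge2$, then $e_1\alpha(\omega_1)\le n/2$ and $m_1\ge4$. In both cases,
\begin{equation}\label{Gain}
\sum_ie_i\,\alpha(\omega_i)\le\frac56\,n.
\end{equation}

Next, we find a gap among the weights. Let $t=\lceil\log_2(1/\eps)\rceil$ and $K=\lceil16/\eps\rceil$, and put $W_s=\lceil k^{1/20}\rceil K^s$ for $0\le s\le t+1$. One of the $t+1$ intervals $(W_s,W_{s+1}]$ contains no $\omega_i$ with $i\le t$. Call it $(V,W]$. Then $W\ge16V/\eps$. Also $W/\eps=k^{1/20+o(1)}$, so $(W/\eps)^{16}\le k\le n$ for large $k$. We claim that
\begin{equation}\label{Heavy}
k\le1+\eps n+\sum_{i:\,\omega_i>W}e_i\omega_i.
\end{equation}

First suppose that $r\ge t$ and $\omega_t>W$. Then the steps of weight at most $W$ all have $i>t$. By \eqref{Tail} and $\alpha(\omega)\ge\omega$, they contribute at most $\eps n$ to $\sum_i e_i\omega_i$, and \eqref{Heavy} follows.

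Otherwise, no step at all has weight in $(V,W]$. Choose $l$ and $l'$ with $N_l=\gamma_{W+1}$ and $N_{l'}=\gamma_{V+1}$. Then the nonzero chain $y_{l'}$ is the image of $y_l$. By Lemma \ref{IsCycle}, $y_l$ is a cycle, and it has at most $n$ edges. So Proposition \ref{Flat} shows that $y_l$ is not $\eps n$-flat, and \eqref{Detect} gives \eqref{Heavy}.

Each weight $\omega_i>W$ satisfies $\omega_i\le\alpha(\omega_i)/\psi(k^{1/20})$. Combining \eqref{Gain} and \eqref{Heavy}, for $k\ge100$ we get
\[0.98\,k\le\frac{5n}{6\,\psi(k^{1/20})}.\]
Since $0.98\cdot\frac65>\frac76$, this proves \eqref{Recursion}.

The right side of \eqref{Recursion} is nondecreasing in $k$. So there is an absolute constant $k_0\ge 3$ such that $\psi(x)\ge\min\{\log x,\frac76\psi(x^{1/20})\}$ for all $x\ge k_0$. Put $c=(\log k_0)^{-1/20}$. Then $\psi(x)\ge c(\log x)^{1/20}$ for $1\le x\le k_0$. Since $(7/6)^{20}>20$, the same bound passes from $x^{1/20}$ to $x$ whenever $x\ge k_0$. By induction, it holds for all $x\ge1$.
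\end{proof}

\section{Brunnian Words: Lower Bound}\label{Brunnian}

In this section, we prove Theorem \ref{BrunnianThm}. For a nontrivial word $g$, let $b(g)$ be the least size of a set $S\subseteq\Sigma$ such that $g$ remains nontrivial when the generators outside $S$ are deleted. This deletion does not change $c_u(g)$ when $u$ uses only letters of $S$. So by Lemma \ref{Magnus}(c), $b(g)$ is the least number of distinct letters in a nonempty string $u$ with $c_u(g)\neq0$, and this minimum is attained with $|u|\le|g|$.

\begin{proof}[Proof of Theorem \ref{BrunnianThm}]
Put $\lambda=9/10$. We must show that $b(w)\le2|w|^\lambda-1$. Let $w$ be a shortest counterexample, with $n=|w|$ and $h=b(w)\ge2$.

List the nonempty strings of length at most $n$ that use fewer than $h$ distinct letters. Order them first by the number of distinct letters, and then by length. This list is admissible, and $w\in N_M$. A shorter nontrivial word $g$ has $b(g)<h$, so it does not lie in $N_M$. Hence Section \ref{Statistics} applies to $w$.

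Let $s_i$ be the number of distinct letters in $u_{l_i}$. We know that $\langle[w],Q_0\rangle_a\ne0$ for some $a$. By \eqref{Fox} and Lemma \ref{Magnus}(b), $w$ has a nonzero coefficient on a string that uses only $a$ and the letters of $u_{l_1},\dots,u_{l_r}$. Therefore
\[h\le1+s_1+\dots+s_r.\]
In particular, $r\ge1$. Note that the exponents $e_i$ do not appear in this bound.

A nontrivial word $g\in N_{l_i-1}$ of length at most $n$ has $b(g)\ge s_i$. By Lemma \ref{ShortWords} and the minimality of $w$,
\[s_1\le2(n/3)^\lambda-1,\qquad s_i\le2(n/2^i)^\lambda-1\quad(i\ge2).\]
If $r=1$, then $h\le2(n/3)^\lambda\le2n^\lambda-1$. If $r\ge2$, then
\[h\le2n^\lambda\Big(3^{-\lambda}+\frac{4^{-\lambda}}{1-2^{-\lambda}}\Big)-1\le2n^\lambda-1,\]
because $3^{-\lambda}<0.373$ and $4^{-\lambda}/(1-2^{-\lambda})<0.620$. In both cases, $w$ is not a counterexample.

Finally, a Brunnian word $w$ on $h$ generators has $b(w)=h$, so $|w|\ge(h/2)^{10/9}$.
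\end{proof}

\section{Conclusion and Future Work}\label{Conclusion}

The following questions remain open.
\begin{enumerate}
\item Is $\alpha(k)\ge k^{1+c}$ for some constant $c>0$ and all large $k$?
\item Is Elkasapy's exponent $\log2/\log\varphi$ optimal?
\item Does every Brunnian word on $h$ generators have length $\Omega(h^2)$?
\item Can statistics of higher order improve the $O(\sqrt n)$ bound in the $k$-deck problem?
\end{enumerate}

For the first question, the main loss in our proof comes from the requirement $n\ge(W/\eps)^{16}$ in Proposition \ref{Flat}. Because of it, each constant-factor gain in \eqref{Recursion} costs a constant factor in $\log k$. The proof of Theorem \ref{BrunnianThm} shows that Section \ref{Statistics} gives a polynomial gain when large exponents cause no loss. What is missing is control of large exponents at coordinates of large weight.

\appendix
\section{Omitted Proofs}\label{Omitted}

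\subsection{Proof of Lemma \ref{Curve}}

We use the following classical fact about plane complete intersections (see \cite{EGH96}). If $f,g\in\BC[X,Y]$ are coprime of degrees $e,t\ge1$, then for each common zero there is a polynomial of degree at most $e+t-2$ that is nonzero there and vanishes at all the other common zeros.

\begin{proof}[Proof of Lemma \ref{Curve}]
We first treat a projection to the plane. Choose complex numbers $\xi_1,\dots,\xi_M,\eta_1,\dots,\eta_M$ that are algebraically independent over $\BQ$, and let $L$ be the field they generate. The map $\pi(z)=(\sum_j\xi_jz_j,\sum_j\eta_jz_j)$ is injective on $S$.

Let $f\in\BC[X,Y]$ be a nonzero polynomial of least degree $s$ vanishing on $\pi(S)$. It is squarefree, and we may take its coefficients in $L$, since the vanishing conditions are linear over $L$. No nonzero polynomial of degree at most $s-1$ vanishes on $\pi(S)$, so $\binom{s+1}{2}\le m$. Hence $s\le\sqrt{2m}\le d/4$.

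Let $f_i$ be an irreducible factor of $f$ over $\BC$, of degree $e$. Let $S_i$ be the set of points of $\pi(S)$ at which $f/f_i$ is nonzero. It is nonempty by the minimality of $s$, and $f_i$ vanishes on it. We claim that $|S_i|\ge ed/4$.

Put $t=\lfloor d/2\rfloor$. The polynomials of degree at most $t$, modulo multiples of $f_i$, form a space of dimension $e(2t+3-e)/2\ge ed/4$. If the claim fails, then some $g$ of degree at most $t$, coprime to $f_i$, vanishes on $S_i$. By the fact above, some $q$ of degree at most $e+t\le3d/4$ is nonzero at exactly one point of $S_i$. Then $(qf/f_i)\circ\pi$ has degree at most $d$ and is nonzero at exactly one point of $S$. This contradicts the hypothesis on $\nu$.

The sets $S_i$ are disjoint, so summing over the factors gives $s\le4m/d$.

Next, we lift the plane curve by Kronecker's method of differentiating in the parameters. For $z\in S$, the coordinates $z_j$ are rational, and $f(\pi(z))=0$ is an identity in $L$. Applying the derivations $\partial/\partial\xi_j$ and $\partial/\partial\eta_j$ of $L$ shows that $z_jf_X(\pi(z))$ and $z_jf_Y(\pi(z))$ are the values at $\pi(z)$ of polynomials of degree at most $s$ that do not depend on $z$.

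Since $f$ is squarefree, we can choose $\tau\in\BC$ so that $p=f_X+\tau f_Y$ is coprime to $f$. Thus there are polynomials $g_j$ of degree at most $s$ with
\[z_j\,p(\pi(z))=g_j(\pi(z))\qquad(z\in S,\ 1\le j\le M).\]
By B\'ezout's theorem, at most $s^2$ points of $S$ have $p(\pi(z))=0$, and we cover each of these by a line. The other points lie in the image of $\{f=0\}$ under the rational map $(g_1/p,\dots,g_M/p)$. A component of degree $e$ maps either into a curve of degree at most $es$, or to a point, which we again cover by a line. The total degree is at most $2s^2\le32m^2/d^2$.
\end{proof}

\subsection{Proof of Proposition \ref{Metabelian}}

This proof combines a convex polygon argument, as in \cite{KLS09}, with a norm argument at roots of unity, as in \cite{Boy97}.

\begin{proof}[Proof of Proposition \ref{Metabelian}]
Let $n=|w|$ and $k\ge2$. The Cayley graph of $F/\gamma_2=\BZ^2$ has first homology $\gamma_2/F''$, so the image $y$ of $[w]$ on $\BZ^2$ is nonzero. Choose a letter $a$ for which
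\[P(s,t):=\sum_{i,j}y\big((i,j),a\big)s^it^j\]
is nonzero. The absolute values of its coefficients sum to at most $n$. The coordinates $i$ and $j$ have weight $1$, so by \eqref{Fox} and Lemma \ref{Magnus}(a,b), $P$ vanishes to order at least $k-1$ at $(1,1)$.

The support of $P$ lies on a closed path of length $n$, so its convex hull has perimeter at most $n$. There are $\Omega(T^2)$ pairwise nonparallel primitive integer vectors with length between $T$ and $2T$. A side perpendicular to such a vector has length at least $T$. So for some $T=O(n^{1/3})$, one of these vectors $(p,q)$ is perpendicular to no side.

Then $pi+qj$ has a unique maximizer on the support, so $P(z^p,z^q)\ne0$. Multiplying by a power of $z$, we get a nonzero $R\in\BZ[z]$ of degree $O(n^{4/3})$ that is divisible by $(z-1)^{k-1}$ and satisfies $|R|\le n$ on the unit circle.

Let $\ell\le x:=(k-1)/\log_2n$ be prime. The product of $R(\zeta)$ over the primitive $\ell$th roots of unity $\zeta$ is an integer. It is divisible by $\ell^{k-1}$, and its absolute value is at most $n^{\ell-1}<2^{k-1}$. So it is zero. These roots are Galois conjugates, so $R$ vanishes at all of them. Therefore $\sum_{\ell\le x}(\ell-1)=O(n^{4/3})$, where the sum is over primes. By Chebyshev's estimates, $x\le n^{2/3+o(1)}$, and so $n\ge k^{3/2-o(1)}$.
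\end{proof}

\end{document}
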